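\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lema}[thm]{Lemma}
\newtheorem{corol}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\PH}{\mathcal{PH}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\First}{First}
\DeclareMathOperator{\Iso}{Iso}
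\DeclareMathOperator{\Rec}{Rec}
\DeclareMathOperator{\Lip}{Lip}

\title[Periodic orbits and physical measures]{The periodic orbit formula for typical volume expanding endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that periodic orbits determine the physical measures on open sets of non-hyperbolic maps. For almost every $C^r$ volume expanding, partially hyperbolic endomorphism of $\TT^d$ with an oriented one-dimensional center, the points of period $n$, weighted by $|\det(I-Df^n)|^{-1}$, equidistribute exponentially fast to the physical measures, and the dynamical determinant extends beyond the unit disk. This confirms, for that class, the conjecture that the formula of Grebogi, Ott and Yorke holds for typical non-hyperbolic systems. Without any domination, the same formula holds for almost every volume expanding endomorphism, provided one omits the orbits that retrace themselves entirely.
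\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and results}

\subsection{Introduction}

Physical measures describe the statistics of most orbits of a dynamical system, and a classical way of computing them is to average over periodic orbits.

Let $f$ be a smooth map of a compact manifold. An invariant probability $\mu$ is \emph{physical} if its basin, the set of $x$ such that $\frac1n\sum_{j<n}\delta_{f^j(x)}\to\mu$, has positive Lebesgue measure. A point $p\in\Fix(f^n)$ is \emph{non-degenerate} if $I-Df^n_p$ is invertible, and its \emph{weight} is
\[
w_n(p)=|\det(I-Df^n_p)|^{-1}.
\]
We write $J^u_n(p)$ for the product of the moduli of the eigenvalues of $Df^n_p$ outside the unit circle. The uniformly hyperbolic theory gives the following; see \cite{Bow,Rue}.

\begin{thm}[Bowen, Ruelle, Sinai]
Let $X$ be a mixing hyperbolic attractor of a $C^2$ diffeomorphism, with physical measure $\mu$. For every continuous $\varphi$,
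\begin{equation}\label{eq:goy}
\lim_{n\to\infty}\sum_{p\in\Fix(f^n)\cap X}\frac{\varphi(p)}{J^u_n(p)}=\lim_{n\to\infty}\sum_{p\in\Fix(f^n)\cap X}w_n(p)\varphi(p)=\int\varphi\,d\mu .
\end{equation}
\end{thm}

Grebogi, Ott and Yorke \cite{GOY} used the first sum to describe the natural measures of chaotic attractors. The second sum appears in the sum rule of Hannay and Ozorio de Almeida \cite{HO} and in cycle expansions \cite{AAC}. Most systems to which these formulas are applied are not hyperbolic. The conjecture that \eqref{eq:goy} remains valid for \emph{typical non-hyperbolic systems} was put forward, with numerical support, by Lai, Nagai and Grebogi \cite{LNG,Lai}.

Rigorous results on such sums rely on uniform hyperbolicity, as in the theory of dynamical determinants \cite{BT}, or on special structure, as in the work of Keller and Nowicki on Collet--Eckmann interval maps \cite{KN}. For $C^\infty$ surface diffeomorphisms, Burguet \cite{Bur} treats unweighted periodic points with exponents bounded away from zero, which lead to measures of maximal entropy. We know of no proof of \eqref{eq:goy} for typical maps in an open set without uniform hyperbolicity.

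One difficulty is that a single almost degenerate orbit can dominate the sum. Another is that the number of periodic points may grow superexponentially, even for Baire generic maps \cite{Kal,AST}, and then both sums are unbounded. So the word typical should be understood in a measure-theoretic sense. In that sense, Kaloshin and Hunt \cite{KH} bounded the number of periodic points by $\exp(Cn^{1+\delta})$, which is far from what \eqref{eq:goy} requires.

The purpose of this paper is to prove the formula for typical volume expanding maps. Fix integers $d\ge2$ and $r\ge2$. An \emph{endomorphism} is a local diffeomorphism of $\TT^d$. We put $J^n(x)=|\det Df^n_x|$ and consider the open set
\[
\cV^r=\{f\text{ a $C^r$ endomorphism}:\ \min J^n>1\text{ for some }n\}.
\]
It contains a neighborhood of every non-invertible conservative endomorphism, for instance of the examples without dominated splitting of Andersson, Carrasco and Saghin \cite{ACS}.

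Suppose that $Df$ maps strictly into itself a continuous field of closed cones around a field of hyperplanes, and that some iterate uniformly expands the vectors in these cones. The vectors which never enter the cones then span a continuous invariant line field $E^c$. We denote by $\PH^r$ the open set of such $f\in\cV^r$ for which $Df$ preserves an orientation of $E^c$. It contains the skew products $(x,y)\mapsto(kx,g_x(y))$ on $\TT^2$ with $1/k<g_x'<k$. Maps of this kind can have both saddles and sources in a transitive set, the form of non-hyperbolicity known as unstable dimension variability \cite{KKGOY}.

In Section \ref{sect:random} we define a compactly supported probability $\PP$ on $C^r(\TT^d,\rr^d)$, depending only on $d$ and $r$, whose support contains $0$.

\begin{defn}
A property holds for \emph{almost every} map in an open set $\mathcal U$ if, for every $C^r$ map $f_0:\TT^d\to\TT^d$ and $\PP$-almost every $\xi$, the map $f_0+\xi$ has the property or lies outside $\mathcal U$.
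\end{defn}

Such a property is dense in $\mathcal U$, and prevalent in the sense of \cite{HSY}.

\subsection{Main result}

We will see that almost every $f\in\cV^r$ has finitely many physical measures $\mu_1,\dots,\mu_k$, and that each $\mu_i$ splits into $q_i$ components which are mixing for $f^{q_i}$. We set
\[
\nu_n=\sum_{i:\ q_i\mid n}q_i\,\mu_i .
\]
If there is only one physical measure $\mu$ and it is mixing, then $\nu_n=\mu$ for all $n$.

\begin{defn}
The sets $P_n\subset\Fix(f^n)$ satisfy the \emph{periodic orbit formula} if there are $C>0$ and $\theta<1$ such that, for all large $n$, the points of $P_n$ are non-degenerate and
\[
\Big|\sum_{p\in P_n}w_n(p)\varphi(p)-\int\varphi\,d\nu_n\Big|\le C\theta^n\|\varphi\|_{\Lip}\qquad\text{for every Lipschitz }\varphi .
\]
\end{defn}

For $\eps>0$ and $p\in\Fix(f^n)$, call an index $i\in\zz/n\zz$ \emph{isolated} if $|f^j(p)-f^i(p)|>e^{-\eps n}$ for all $j\neq i$ in $\zz/n\zz$. We define three subsets of $\Fix(f^n)$:
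\begin{itemize}
\item $\First_n^\eps$, where the index $0$ is isolated;
\item $\Iso_n^\eps$, where at least one index is isolated;
\item $\Rec_n^\eps$, where at least one index is not isolated.
\end{itemize}
Thus $\Iso_n^\eps$ omits only the orbits which pass exponentially close to \emph{each} of their points a second time.

\begin{thmx}\label{thm:main}
Almost every $f\in\cV^r$ has finitely many physical measures, which are absolutely continuous and whose basins have full Lebesgue measure. Moreover:
\begin{enumerate}
\item For every sufficiently small $\eps>0$, the sets $\Iso_n^\eps$ satisfy the periodic orbit formula.
\item If $f\in\PH^r$, then all periodic points are non-degenerate and the full sets $\Fix(f^n)$ satisfy the periodic orbit formula.
\item If $f\in\PH^r$, then the dynamical determinant
\[
d_f(z)=\exp\Big(-\sum_{n\ge1}\frac{z^n}{n}\sum_{p\in\Fix(f^n)}w_n(p)\Big)
\]
is the product of $\prod_i(1-z^{q_i})$ and a holomorphic function without zeros on a disk of radius larger than $1$. In particular, the order of its zero at $z=1$ is the number of physical measures.
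\end{enumerate}
\end{thmx}

Nothing is assumed about the center exponents $\int\log\|Df|_{E^c}\|\,d\mu_i$. When they have a common sign, we also recover the weights of Grebogi, Ott and Yorke.

\begin{corol}\label{cor:goy}
For almost every $f\in\PH^r$ the following holds. If the center exponents of the physical measures are all negative or all positive, then for every continuous $\varphi$
\[
\sum_{p\in\Fix(f^n)}\frac{\varphi(p)}{J_n^u(p)}-\int\varphi\,d\nu_n\longrightarrow0 .
\]
\end{corol}

\begin{rmk}
We do not know whether the orbits omitted in item (1) are negligible outside $\PH^r$. Our methods also say nothing about volume contracting systems such as H\'enon maps, for which the conjecture remains open.
\end{rmk}

\subsection{Virtual expansion, first returns and recurrent orbits}

Theorem \ref{thm:main} is deduced from three statements. The first concerns the virtually expanding maps of Tsujii \cite{T22}, whose inverse branches contract frequencies on average (Definition \ref{def:ve}). Tsujii expects such maps to be generic among volume expanding ones \cite[Remark 2]{T22}. We need a measure-theoretic version of this as a tool.

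\begin{thmx}\label{thm:ve}
Almost every $f\in\cV^r$ is virtually expanding.
\end{thmx}

The central step is the formula for the periodic points which make no close return before their period.

\begin{thmx}\label{thm:first}
For almost every $f\in\cV^r$ and every sufficiently small rational $\eps>0$, the sets $\First_n^\eps$ satisfy the periodic orbit formula.
\end{thmx}

Partial hyperbolicity is used only to control the remaining points.

\begin{thmx}\label{thm:rec}
For almost every $f\in\PH^r$, all periodic points are non-degenerate and, for every $\eps>0$, the total weight of $\Rec_n^\eps$ decays exponentially.
\end{thmx}

\subsection{Ideas of the proofs}

The total weight of $\Fix(f^n)$ is the value at $0$ of the density of the image of Lebesgue measure under $F(x)=f^n(x)-x$. For a virtually expanding map, the spectral gap of the transfer operator computes the average of this density over a ball of radius $e^{-\eps'n}$. We have to pass from this average to the value at one point.

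For Theorem \ref{thm:first} we do so by a variance estimate. The last step of an orbit with no early return can be perturbed without affecting the other steps. Two such orbits therefore close up independently, unless their last points are very close. Close pairs are rare because $f$ expands volume: a backward orbit which has to end in a small ball has no choice of branch for many steps, and each forced step costs a definite factor.

The same observation on forced branches shows, in Theorem \ref{thm:ve}, that different preimages of a point can be perturbed independently. For Theorem \ref{thm:rec} we push the map along $E^c$. All the passages of an orbit through a region then move it in the same direction, so there are no cancellations.

Several of these tools come from earlier work. Random local perturbations were used by Tsujii \cite{T05} to bound the number of non-transversal inverse branches of partially hyperbolic surface endomorphisms. Perturbing one step of a periodic trajectory at a time is the method of Kaloshin and Hunt \cite{KH}, and pushing along an oriented center is used in the closing lemma of Gan and Shi \cite{GS}. Random flat traces over a fixed expanding map were studied by Gossart \cite{Gos}.

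\subsection{Organization of the paper}

Section \ref{sect:random} introduces the random perturbations and the estimate on forced branches. Section \ref{sect:ve} contains the deterministic properties of virtually expanding maps, and Section \ref{sect:tools} the Kac--Rice formulas. Theorems \ref{thm:ve}, \ref{thm:first} and \ref{thm:rec} are proved in Sections \ref{sect:B}, \ref{sect:C} and \ref{sect:D}. Theorem \ref{thm:main} is proved in Section \ref{sect:A} and Corollary \ref{cor:goy} in Section \ref{sect:cor}.

\section{Random volume expanding endomorphisms}\label{sect:random}

\subsection{Uniform constants and forced branches}

We write $x_j=f^j(x)$. Each map in $\cV^r$ has a neighborhood $\cW$ with constants $\Lambda\ge2$ and $a,\delta_0,C>0$ such that every $f\in\cW$ satisfies
\begin{gather}
\|Df\|,\ \|(Df)^{-1}\|,\ \|D^2f\|\le\Lambda,\qquad J^n\ge C^{-1}e^{an}\quad(n\ge0),\label{eq:const}\\
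|f(x)-f(y)|\ge|x-y|/\Lambda\quad\text{whenever }|x-y|\le4\delta_0 .\label{eq:inj}
\end{gather}
All our neighborhoods have these properties. We put $\alpha=a/\log\Lambda$. The letter $C$ denotes constants independent of $n$ and of the small scales, and uniform on $\cW$ unless stated otherwise. Note that $f$ has degree at most $\Lambda^d$, and that $f^\ell$ is injective on sets of diameter at most $4\delta_0\Lambda^{-\ell}$.

\begin{lema}\label{lem:forced}
For $j,\ell\ge1$, the map $f^\ell$ is injective on
\[
E_{j,\ell}=\{x:\ |x_{j+t}-x_t|\le2\delta_0\text{ for }0\le t<\ell\}.
\]
Consequently $\Leb(E_{j,\ell})\le Ce^{-a\ell}$, and $\Leb\{x:|x_j-x|\le\rho\}\le C\rho^\alpha$ for all $\rho>0$.
\end{lema}

\begin{proof}
Let $x,x'\in E_{j,\ell}$ satisfy $x_{t+1}=x'_{t+1}$ for some $t<\ell$. Since $j\ge1$, we have $x_{j+t}=x'_{j+t}$. Hence $|x_t-x'_t|\le4\delta_0$, and $x_t=x'_t$ by \eqref{eq:inj}. Descending induction gives the injectivity, so $\int_{E_{j,\ell}}J^\ell\le1$. For the last bound take $\ell=\lfloor\log(2\delta_0/\rho)/\log\Lambda\rfloor$.
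\end{proof}

\subsection{The probability $\PP$}

A \emph{scale} is a number $\rho=2^{-j}$ with $j\ge4$. For every $0<\rho\le1/16$ fix a maximal $\rho$-separated set $G_\rho\subset\TT^d$. A \emph{cell of scale $\rho$} is a point $c\in G_\rho$, with cells of different scales regarded as different. Fix a smooth $\beta:\rr^d\to[0,1]$ which equals $1$ on $B(0,2)$ and has compact support in the open ball $B(0,3)$. Let $\kappa=r+1$. We define $\PP$ as the law of
\begin{equation}\label{eq:noise}
\xi(x)=\sum_{\rho}\ \sum_{c\in G_\rho}\rho^\kappa\,\beta\Big(\frac{x-c}\rho\Big)\Big(u_c+U_c\,\frac{x-c}{\rho}\Big),
\end{equation}
where $\rho$ runs over the scales. The entries of the vectors $u_c\in\rr^d$ and of the $d\times d$ matrices $U_c$ are independent, with density $\max(1-|t|,0)$. The terms of scale $\rho$ together have $C^r$ norm $O(\rho)$, so the support of $\PP$ is compact.

A \emph{model} is the law of $f=f_0+\xi$ when the sum \eqref{eq:noise} is restricted to the scales $\rho\le\rho_0$, for some $f_0$ and $\rho_0$. If $\cS$ is a set of cells, $f^{\cS}$ denotes the map obtained by setting their variables to zero. It belongs to the support of the model.

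\begin{lema}\label{lem:local}
Let $\mathcal A$ be a set of $C^r$ maps. Suppose that each $f\in\mathcal A$ has an open neighborhood $\cW$ such that $\mathcal A$ is negligible for every model supported in $\cW$. Then almost every map lies outside $\mathcal A$.
\end{lema}

\begin{proof}
Countably many such $\cW$ cover $\mathcal A$. Conditioned on the variables of scale larger than $\rho_0$, the law of $f_0+\xi$ is a model, whose support has diameter $O(\rho_0)$. If $f_0+\xi\in\cW$, this support lies in $\cW$ for small $\rho_0$. Apply Fubini's theorem for each $\cW$ and each $\rho_0$.
\end{proof}

\section{Virtually expanding endomorphisms}\label{sect:ve}

Fix $0<s<1/2$. For a unit vector $\eta\in\rr^d$ put
\[
\omega_n(y,\eta)=\frac{1}{J^n(y)\,|(Df^n_y)^T\eta|^{2s}},\qquad b_n(x,\eta)=\sum_{y\in f^{-n}(x)}\omega_n(y,\eta),\qquad\bar b_n=\sup b_n .
\]
If $\zeta_z$ denotes the unit vector in the direction of $(Df^m_z)^T\eta$, the chain rule gives
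\begin{equation}\label{eq:chain}
b_{m+n}(x,\eta)=\sum_{z\in f^{-m}(x)}\omega_m(z,\eta)\,b_n(z,\zeta_z).
\end{equation}
So $\bar b_n$ is submultiplicative, and $\bar b(f)=\lim\bar b_n^{1/n}=\inf\bar b_n^{1/n}$ exists.

\begin{defn}[Tsujii \cite{T22}]\label{def:ve}
The map $f$ is \emph{virtually expanding} if $\bar b(f)<1$ for some $s$, which we always take in $(0,1/2)$.
\end{defn}

\subsection{The spectral gap}

Let $Lu(x)=\sum_{f(y)=x}u(y)/J^1(y)$ be the transfer operator. The next result is proved in \cite{T22} for a single $C^\infty$ map. We need finite smoothness and uniform constants, so we include a proof along the same lines.

\begin{prop}\label{prop:LY}
A virtually expanding map in $\cV^r$ has a neighborhood $\cW$ and an integer $N$ such that every $f\in\cW$ is virtually expanding and satisfies
\[
\|L^Nu\|_{H^s}\le\tfrac12\|u\|_{H^s}+C\|u\|_{L^1}.
\]
In particular $\|L^n\|_{H^s}\le C$ and $\|L^n1\|_{L^2}\le C$ for all $n$ and all $f\in\cW$.
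\end{prop}

\begin{proof}
On $\rr^d$ let $[u]^2=\int|\eta|^{2s}|\hat u(\eta)|^2d\eta$. This is a constant multiple of $\iint|u(x)-u(y)|^2|x-y|^{-d-2s}dx\,dy$, an expression which also defines $[u]$ on $\TT^d$. The double integral gives the following facts, each up to an error $O(\|u\|_{L^2}^2)$:
\begin{itemize}
\item the two definitions agree for functions supported in a small ball;
\item $\sum_k[\chi_ku]^2=[u]^2$ for finitely many Lipschitz functions with $\sum_k\chi_k^2=1$;
\item multiplication by a Lipschitz function bounded by $2$, or a $2$-bi-Lipschitz change of variables near the support, multiplies $[u]^2$ by at most a constant depending on $d$ and $s$.
\end{itemize}

Given $N$, take smooth $\chi_k$ with $\sum\chi_k^2=1$, supported in small balls $B_k$ centered at points $z_k$. Let $\phi_i$ be the inverse branches of $f^N$ on $B_k$, and put $A_i=Df^N_{\phi_i(z_k)}$ and $J_i=|\det A_i|$. If the balls are small enough, $\phi_i\circ A_i$ is $2$-bi-Lipschitz and $J_i/J^N\le2$ on $\phi_i(B_k)$. Write $\chi_kL^Nu=\sum_iv_i$, where
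\[
v_i=(u_{k,i}/J^N)\circ\phi_i,\qquad u_{k,i}=1_{\phi_i(B_k)}\,(\chi_k\circ f^N)\,u .
\]
By the Cauchy--Schwarz inequality,
\[
|\eta|^{2s}\Big|\sum_i\hat v_i(\eta)\Big|^2\le\bar b_N\sum_iJ_i\,|A_i^T\eta|^{2s}\,|\hat v_i(\eta)|^2 .
\]
Integrating, we obtain
\[
[\chi_kL^Nu]^2\le\bar b_N\sum_iJ_i^2\,[v_i\circ A_i]^2\le C_{d,s}\,\bar b_N\sum_i[u_{k,i}]^2+C_N\|u\|^2_{L^2}.
\]
The squares of the multipliers defining the $u_{k,i}$ add up to $1$. Summing over $k$ gives $[L^Nu]^2\le C_{d,s}\bar b_N[u]^2+C_N\|u\|_{L^2}^2$. Choose $N$, and then $\cW$, so that $\bar b_N<1$ and $C_{d,s}\bar b_N<1/16$ on $\cW$. The first inequality now follows from $\|u\|_{L^2}\le\delta\|u\|_{H^s}+C_\delta\|u\|_{L^1}$ with $\delta$ small. Iterating it and using $\|L\|_{L^1}=1$ gives the rest.
\end{proof}

Fix a virtually expanding $f$. By Hennion's theorem \cite{Hen}, $L$ is quasi-compact on $H^s$. Also, a ball of $H^s$, which is compact in $L^1$, attracts the orbits of all probability densities. For a Markov operator with this property, the theorem of Lasota, Li and Yorke \cite{LLY} provides finitely many probability densities $h_i$ with disjoint supports, bounded functions $k_i\ge0$ and a permutation $\pi$ such that $Lh_i=h_{\pi(i)}$ and
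\[
\|L^nu-\Pi_nu\|_{L^1}\to0,\qquad\text{where }\ \Pi_nu=\sum_i\Big(\int uk_i\Big)h_{\pi^n(i)} .
\]
The $h_i$ are limits of bounded sequences in $H^s$, so they belong to $H^s$. Quasi-compactness then gives $\theta<1$ and $C$, depending on $f$, with
\begin{equation}\label{eq:gap}
\|L^n-\Pi_n\|_{H^s}\le C\theta^n .
\end{equation}
We have $\sum k_i=1$ and $\int k_ih_j=\delta_{ij}$, and therefore $k_ih_j=\delta_{ij}h_j$.

Each cycle of $\pi$, of length $q_i$, gives an ergodic absolutely continuous measure $\mu_i$, the average of the $q_i$ densities in the cycle. The set $\{\sum h_i>0\}$ is forward invariant modulo null sets and its $L^n1$-mass tends to $1$, so almost every orbit enters it. Hence the basins of the $\mu_i$ have full measure, and the $\mu_i$ are all the physical measures. The density of $\nu_n$ is $\sum_{\pi^n(i)=i}h_i$.

\subsection{Smoothed traces}

Fix a smooth probability density $\psi$ supported in the unit ball of $\rr^d$, and let $\psi_\tau(v)=\tau^{-d}\psi(v/\tau)$. Given $n$, we put
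\[
F(x)=f^n(x)-x\in\TT^d,\qquad\mathcal F_\rho=\{x:\ |x_j-x_0|>\rho\text{ for }1\le j<n\}.
\]

\begin{prop}\label{prop:smooth}
Let $f$ be virtually expanding and $0<10\tau\le\rho\le1/16$. With constants depending on $f$,
\begin{align}
\Big|\int\varphi\,\psi_\tau(F)\,dx-\int\varphi\,d\nu_n\Big|&\le C\big(\tau^s+\tau^{-d-1}\theta^n\big)\|\varphi\|_{\Lip},\label{eq:sm1}\\
\int_{\TT^d\setminus\mathcal F_\rho}\psi_\tau(F)\,dx&\le Cn\big(\rho^{\alpha/2}+\tau^{-2d-2}\theta^{n/2}\big).\label{eq:sm2}
\end{align}
\end{prop}

\begin{proof}
Let $e_k(x)=e^{2\pi ik\cdot x}$. Expanding $\psi_\tau$ in a Fourier series,
\[
\int\varphi\,\psi_\tau(F)\,dx=\sum_{k\in\zz^d}\hat\psi(\tau k)\int e_k\,L^n(\varphi e_{-k}).
\]
By \eqref{eq:gap}, replacing $L^n$ by $\Pi_n$ causes an error at most $C\tau^{-d-1}\theta^n\|\varphi\|_{\Lip}$. The resulting sum is
\[
\sum_i\iint\varphi(x)k_i(x)\,\psi_\tau(y-x)\,h_{\pi^n(i)}(y)\,dy\,dx=\sum_i\int\varphi\,k_i\,h_{\pi^n(i)}+O(\tau^s\|\varphi\|_\infty),
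\]
because $h_i\in H^s$. The last sum equals $\int\varphi\,d\nu_n$, which proves \eqref{eq:sm1}.

For \eqref{eq:sm2}, fix $1\le j<n$ and let $I_j$ be the integral of $\psi_\tau(F)$ over $\{|x_j-x_0|\le\rho\}$. For $q\in G_\tau$ put $\chi_q=\beta((\cdot-q)/\tau)$ and $B_q=\overline B(q,2\tau)$. Then
\[
\psi_\tau(F(x))\le C\tau^{-d}\sum_{q:\,|x_0-q|\le\tau}\chi_q(x_0)\,1_{B_q}(x_n).
\]
Let $\bar h=\sum h_i\in L^2$. For $u\ge0$ we have $\Pi_ju\le(\int u)\bar h$.

Suppose that $j\ge n/2$. On the region of integration, $x_j$ lies in $E=\{y:|f^{n-j}(y)-y|\le2\rho\}$. Since $\|\chi_q\|_{H^s}\le C\tau^{-1}$ and the balls $B_q$ have bounded overlap,
\[
I_j\le C\tau^{-d}\sum_q\int_E(1_{B_q}\circ f^{n-j})\,L^j\chi_q\le C\int_E\bar h+C\tau^{-2d-1}\theta^{j}.
\]

Suppose that $j<n/2$. Put $u_q=\beta((\cdot-q)/\rho)\,L^j\chi_q$ and $E=\{y:|f^j(y)-y|\le4\rho\}$. Then $\|u_q\|_{H^s}\le C\tau^{-2}$ and $\int u_q\le\Leb(E\cap B(q,3\tau))$. Hence
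\[
I_j\le C\tau^{-d}\sum_q\int_{B_q}L^{n-j}u_q\le C\int_E\Big(\tau^{-d}\int_{B(y,5\tau)}\bar h\Big)dy+C\tau^{-2d-2}\theta^{n-j}.
\]
In both cases the function integrated over $E$ is bounded in $L^2$, and $\Leb(E)\le C\rho^\alpha$ by Lemma \ref{lem:forced}. The Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\subsection{Orbits that retrace a segment}

For $0<\eps\le\log2$, let $\ell=\lfloor\eps n/(4\log\Lambda)\rfloor$. Let $\mathcal R_n^\eps(f)$ be the set of $x$ for which there are $0\le i<i'\le n-\ell$ with $|x_{i+t}-x_{i'+t}|\le2\delta_0$ for all $0\le t<\ell$. This is a condition on $x_0,\dots,x_{n-1}$ only.

\begin{lema}\label{lem:rec}
Let $\cW$ be as in Proposition \ref{prop:LY}, let $f,g\in\cW$, and let $n$ be large.
\begin{enumerate}
\item $\Leb(\mathcal R_n^\eps(g))\le Cn^2e^{-\alpha\eps n/8}$.
\item If $p\in\Rec_n^\eps$ for $f$ and $|g^j(x)-f^j(p)|\le\delta_0/2$ for $0\le j<n$, then $x\in\mathcal R_n^\eps(g)$.
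\end{enumerate}
\end{lema}

\begin{proof}
The set $\mathcal R_n^\eps(g)$ is a union of at most $n^2$ sets $g^{-i}(E_{i'-i,\ell})$. Each has measure at most $\|L^i1\|_{L^2}\Leb(E_{i'-i,\ell})^{1/2}\le Ce^{-a\ell/2}$. This gives (1).

For (2), take $i\ne i'$ in $\zz/n\zz$ with $|p_i-p_{i'}|\le e^{-\eps n}$. Then $|p_{i+t}-p_{i'+t}|\le\delta_0$ for $0\le t<3\ell$. As $3\ell\le n$, each of the indices $i+t$ and $i'+t$ passes from $n-1$ to $0$ at most once. So there are $\ell$ consecutive values of $t$ during which neither does.
\end{proof}

\section{Other tools: Kac--Rice formulas}\label{sect:tools}

In this section $f$ is distributed according to a model supported in $\cW$, and $n$ is fixed. We write $w_n(x)=|\det DF_x|^{-1}$, also for non-periodic $x$. For a function $h\ge0$ and $v\in\TT^d$, let
\[
W_h(v)=\sum_{F(x)=v}h(x)\,w_n(x),
\]
where the sum runs over the non-degenerate solutions.

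Let $c$ be a cell of scale $\rho$. We say that $x$ \emph{ends in $c$} if $c$ is the point of $G_\rho$ nearest to $x_{n-1}$, with ties broken by a fixed rule, and $x_0,\dots,x_{n-2}\notin B(c,3\rho)$. If $x_{n-1}$ is at distance more than $4\rho$ from $x_0,\dots,x_{n-2}$, then $x$ ends in exactly one cell of scale $\rho$.

The set of points ending in $c$, and the segments $x_0,\dots,x_{n-1}$ of their orbits, do not depend on $(u_c,U_c)$. Let $F^c$ correspond to $f^{\{c\}}$. Near such a point,
\begin{equation}\label{eq:last}
F(x)=F^c(x)+\rho^\kappa\Big(u_c+U_c\frac{x_{n-1}-c}\rho\Big),\qquad DF_x=DF^c_x+\rho^{\kappa-1}U_c\,Df^{n-1}_x .
\end{equation}
We denote by $\mathfrak p_\rho$ the density of $\rho^\kappa u_c$. It is bounded by $\rho^{-\kappa d}$ and has Lipschitz constant at most $C\rho^{-\kappa(d+1)}$.

\begin{lema}\label{lem:KR}
Fix $v$. Almost surely, all the solutions of $F(x)=v$ which end in some cell are non-degenerate. If $h$ is supported on the points ending in $c$ and does not depend on $u_c$, then
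\begin{equation}\label{eq:KR}
\EE_{u_c}W_h(v)\le\int h(x)\,\mathfrak p_\rho\big(v-F_0(x)\big)\,dx,\qquad F_0=F|_{u_c=0},
\end{equation}
with equality if $h$ vanishes where $DF$ is singular. In particular, let $h\ge0$ be a fixed Borel function of $(x_0,\dots,x_{n-1})$ which vanishes unless $x_{n-1}$ is at distance more than $4\rho$ from the other points. Then
\begin{equation}\label{eq:KR2}
\EE\,W_h(v)\le\rho^{-\kappa d}\,\EE\int h\,dx .
\end{equation}
\end{lema}

\begin{proof}
By \eqref{eq:last}, the solutions ending in $c$ are preimages of $v-\rho^\kappa u_c$ under $F_0$, and $DF=DF_0$ there. Sard's theorem gives the first assertion, and the area formula gives \eqref{eq:KR}. Summing over $c$ gives \eqref{eq:KR2}.
\end{proof}

\begin{lema}\label{lem:det}
If $x$ ends in a cell $c$ of scale $\rho$, the probability with respect to $U_c$ that $|\det DF_x|<e^{an/2}$ is at most $C\rho^{-\kappa}e^{-an/(2d)}$.
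\end{lema}

\begin{proof}
By \eqref{eq:last}, $|\det DF_x|=J^{n-1}(x)\rho^{(\kappa-1)d}|\det(U_c+A)|$, where $A$ does not depend on $U_c$. If $|\det(U_c+A)|<t$, then some row of $U_c+A$ is within $t^{1/d}$ of the span of the preceding rows. This has probability at most $Ct^{1/d}$. Now use \eqref{eq:const}.
\end{proof}

The last lemma treats two orbits which end in the same cell. What matters is that their distance $t$ costs only a factor $t^{-d}$, whatever the value of $\kappa$.

\begin{lema}\label{lem:pair}
Let $c$ be a cell of scale $\rho$ and $0<t<\rho$. Let $P$ be the set of pairs $(x,x')$ such that $x$ ends in $c$, the points $x'_0,\dots,x'_{n-2}$ avoid $B(c,3\rho)$, and $t/2<|x'_{n-1}-x_{n-1}|\le t$. Then
\[
\EE_{u_c,U_c}\sum_{\substack{(x,x')\in P\\F(x)=v,\ F(x')=v'}}w_n(x)w_n(x')\le C\rho^{-2\kappa d}\,t^{-d}\,\Leb\{(x,x')\in P:\ |x'-x-v+v'|\le\Lambda t\},
\]
where the sum runs over non-degenerate solutions.
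\end{lema}

\begin{proof}
The set $P$ does not depend on $(u_c,U_c)$, and \eqref{eq:last} holds for both $x$ and $x'$. Divide $P$ into $d$ parts, so that on the $k$-th part the $k$-th coordinate of $x'_{n-1}-x_{n-1}$ has modulus at least $t/(2\sqrt d)$. On that part, let $\omega\in[-1,1]^{2d}$ consist of $u_c$ and the $k$-th column of $U_c$, and fix all the other variables.

For $X=(x,x')$ we have $\Phi(X,\omega):=(F(x),F(x'))=\Phi_0(X)+T(X)\omega$, with $T(X)$ linear and $|\det T(X)|\ge C^{-1}\rho^{2\kappa d}t^d$. The equation $\Phi=(v,v')$ therefore determines at most one $\omega=\Omega(X)$ in the cube, and $\Omega$ is locally $C^1$. Differentiation gives
\[
|\det D\Omega|=\frac{|\det D_X\Phi|}{|\det T|}=\frac1{w_n(x)w_n(x')\,|\det T|}.
\]
By the area formula for $\Omega$, the expectation in $\omega$ is at most the integral of $1/|\det T|$ over the $X$ for which $\Omega(X)$ exists. For such $X$, and the corresponding map $f\in\cW$, we have $|x'-x-v+v'|=|x'_n-x_n|\le\Lambda t$.
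\end{proof}

\section{Proof of Theorem \ref{thm:ve}}\label{sect:B}

We work in a fixed neighborhood $\cW_0$ satisfying \eqref{eq:const} and \eqref{eq:inj}. Choose $s\in(0,1/2)$ with $2s\log\Lambda\le a/2$, and let $\gamma=2sa/d$. Then
\begin{equation}\label{eq:single}
\omega_n\le Ce^{-an/2},\qquad\iint b_n(x,\eta)\,dx\,d\eta\le C\int\|Df^n_y\|^{-2s}dy\le Ce^{-\gamma n}.
\end{equation}
For the second estimate we changed variables and used $\int|A^T\eta|^{-2s}d\eta\le C\|A\|^{-2s}$, which holds because $2s<1$. The first estimate implies $\bar b\le\Lambda^d$.

Let $M$ be a large integer, depending only on $\cW_0$ and specified below, and let $\eps=\min(a/(5M),\gamma/9,1)$. We prove the following.

\medskip
\noindent\textbf{Claim.} \emph{Let $1\le R\le e\Lambda^d$. Consider a model supported in a set $\cW\subset\cW_0$ on which $\bar b_n\le CR^n$ for all $n$. Then $\bar b(f)<Re^{-\eps}$ almost surely.}
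\medskip

The theorem follows from the claim. Indeed, for $k\ge0$, a map with $e^{k\eps}\le\bar b<e^{(k+1)\eps}$ has such a neighborhood $\cW$ with $R=e^{(k+1)\eps}$, by submultiplicativity. By Lemma \ref{lem:local} these maps form a negligible set.

To prove the claim, let $n$ be large, $m=\lfloor n/M\rfloor$, and let $\rho$ be the scale in $(\Lambda^{-3m}/2,\Lambda^{-3m}]$. Fix $(x,\eta)$ and put $Z=f^{-m}(x)$. The points of $Z$ are $4\delta_0\Lambda^{-m}$-separated.

\medskip
\emph{Step 1: returning branches.} Consider a backward orbit $x=x_0,x_{-1},\dots,x_{-n}$. Call it \emph{returning} if $x_{-m-k}$ is within $4\rho$ of $Z$ for some $m\le k\le n-m$. In that case $x_{-k+t}$ is within $4\rho\Lambda^{2m}\le\delta_0$ of $f^t(x)$ for $0\le t\le m$. By \eqref{eq:inj}, the point $x_{-k+m}$ then determines the next $m$ preimages. By \eqref{eq:chain} and \eqref{eq:single}, the returning orbits contribute to $b_n(x,\eta)$ at most
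\[
\sum_k\bar b_{k-m}\cdot Ce^{-am/2}\cdot\bar b_{n-k}\le Cne^{-am/2}R^n .
\]

For $z\in Z$, let $b^*(z)$ be the part of $b_{n-m}(z,\zeta_z)$ coming from non-returning orbits. Call $z$ \emph{heavy} if $b^*(z)>e^{-\gamma n/2}$. Let $N$ be an integer independent of $n$, chosen in Step 3. If there are at most $(2m+1)N+m$ heavy points, then \eqref{eq:chain} gives
\begin{equation}\label{eq:good}
b_n(x,\eta)\le CNne^{-am/2}R^n+CR^me^{-\gamma n/2}\le R^ne^{-2\eps n}
\end{equation}
for large $n$. Here we require $M$ to be so large that $R^m\le e^{\gamma n/4}$.

\medskip
\emph{Step 2: selecting independent branches.} Suppose that there are more heavy points. For $z,z'\in Z$, draw an arrow $z'\to z$ if $|f^k(z')-z|\le4\rho\Lambda^m$ for some $1\le k\le m$. By the separation of $Z$, at most $m$ arrows leave each point. If $z\to z$, then $z\in E_{k,m}$ for some $k\le m$, so by Lemma \ref{lem:forced} there are at most $m$ such points. A directed graph with $V$ vertices and out-degrees at most $m$ has an independent set of size at least $V/(2m+1)$. We can thus find heavy points $z_1,\dots,z_N$ with no arrows among them and no loops.

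Choose cells $c_i\in G_\rho$ with $|z_i-c_i|\le\rho$, and let $\cS=\{c_1,\dots,c_N\}$. The balls $B(c_i,3\rho)$ are disjoint. Since there are no arrows, they are avoided by the points $f^k(z_j)$ with $1\le k\le m$, and by the preimages of the $z_j$ of orders $1,\dots,m-1$. They are also avoided by the deeper points of the non-returning orbits. Hence, with $g=f^{\cS}$,
\[
y_i:=f(z_i)\in g^{-(m-1)}(x),\qquad b^g_{n-m}(z_i,\zeta_{z_i})\ge b^*(z_i)>e^{-\gamma n/2}.
\]
Moreover $\zeta_{z_i}$ is the direction of $(Df_{z_i})^T\eta_i$, where $\eta_i$ is the unit vector in the direction of $(Dg^{m-1}_{y_i})^T\eta$.

\medskip
\emph{Step 3: the probability.} Fix $\cS$, condition on the variables outside $\cS$, and fix $y_1,\dots,y_N\in g^{-(m-1)}(x)$. For each $i$ we consider the event that some $z\in\overline B(c_i,\rho)$ satisfies
\[
g(z)+\rho^\kappa\Big(u_{c_i}+U_{c_i}\frac{z-c_i}\rho\Big)=y_i,\qquad b_{n-m}^g(z,\zeta)>e^{-\gamma n/2},
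\]
where $\zeta$ is the direction of $(Dg_z+\rho^{\kappa-1}U_{c_i})^T\eta_i$. These $N$ events are independent.

For fixed $U_{c_i}$, the first equation expresses $u_{c_i}$ as a $C\rho^{-\kappa}$-Lipschitz function of $z$. For fixed $z$, the law of $\zeta$ has density at most $C\rho^{-\kappa d}$ on the sphere. By \eqref{eq:single} and Markov's inequality, each event has probability at most $C\rho^{-2\kappa d}e^{\gamma n/2}e^{-\gamma(n-m)}$. Summing over the choices of the $c_i$ and the $y_i$, we find that \eqref{eq:good} fails with probability at most
\[
\big(C\rho^{-(2\kappa+1)d}\Lambda^{dm}e^{\gamma m}e^{-\gamma n/2}\big)^N\le e^{-\gamma Nn/4},
\]
if $M$ is large enough.

By \eqref{eq:const}, $\log b_n$ has Lipschitz constant at most $e^{Cn}$. So there is a fixed set of at most $e^{Kn}$ pairs $(x,\eta)$, with $K$ independent of $n$ and $f$, on which $b_n$ exceeds $\bar b_n/2$ somewhere. Take $N>8K/\gamma$. With probability tending to $1$, \eqref{eq:good} holds on this whole set, and then
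\[
\bar b(f)\le\bar b_n^{1/n}\le2^{1/n}Re^{-2\eps}<Re^{-\eps}.
\]
This proves the claim and the theorem.\qed

\section{Proof of Theorem \ref{thm:first}}\label{sect:C}

By Theorem \ref{thm:ve} and Lemma \ref{lem:local}, we may consider a model supported in a neighborhood $\cW$ given by Proposition \ref{prop:LY}. Fix $A\ge2$ with $\alpha A\ge2\kappa d+2d+5$, and put $A'=\kappa(2d+1)A+2d+4$. Let $\eps>0$ be small and $n$ large. We set
\[
\rho=e^{-\eps n},\qquad\tau=\rho^{A'},\qquad\mathcal F=\mathcal F_\rho,
\]
and let $\rho_1$ and $\rho_2$ be the largest scales not exceeding $\rho/(20\Lambda)$ and $\rho^A$, respectively. Note that $\First_n^\eps=\Fix(f^n)\cap\mathcal F$.

Divide $\TT^d$ into at most $C\rho^{-d}$ cubes $Q$ of diameter at most $\rho/10$. If $x,x'\in Q\cap\mathcal F$, possibly equal, and $|F(x)|\le\tau$, then
\begin{equation}\label{eq:avoid}
|x'_j-x_{n-1}|\ge\frac{|x'_{j+1}-x_n|}{\Lambda}>\frac\rho{2\Lambda}\ge10\rho_1\qquad(0\le j\le n-2).
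\end{equation}
Let $h_Q$ be the indicator of $Q\cap\mathcal F\cap\{|\det DF|\ge e^{an/2}\}$, and write $W_Q=W_{h_Q}$.

\subsection{The variance estimate}

\begin{prop}\label{prop:var}
If $\eps$ is small enough, depending on $\cW$, then for $|v|,|v'|\le\tau$
\[
\EE\big(W_Q(v)-W_Q(v')\big)^2\le C\rho^{2d+4}.
\]
\end{prop}

\begin{proof}
The product $W_Q(v)W_Q(v')$ is a sum over pairs $(x,x')$ with $F(x)=v$ and $F(x')=v'$. We split it according to $\delta=|x_{n-1}-x'_{n-1}|$. We will show that the expected contribution of the pairs with $\delta>4\rho_2$ varies by at most $C\rho^{2d+4}$ as $v,v'$ vary, and that the expected contribution of the other pairs is at most $C\rho^{2d+4}$. Expanding the square then gives the result.

\medskip
\emph{Distant pairs: $\delta>4\rho_2$.} For distinct cells $c,c'$ of scale $\rho_2$, let $P_{c,c'}$ be the set of pairs $(x,x')$ such that
\begin{itemize}
\item $h_Q(x)h_Q(x')=1$ and $\delta>4\rho_2$;
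\item $x$ ends in $c$ and $x'$ ends in $c'$;
\item $x_0,\dots,x_{n-1}$ avoid $B(c',3\rho_2)$, and $x'_0,\dots,x'_{n-1}$ avoid $B(c,3\rho_2)$.
\end{itemize}
These sets are disjoint and do not depend on $v,v'$. By \eqref{eq:avoid}, every distant pair of solutions lies in one of them. By \eqref{eq:last}, $P_{c,c'}$ does not depend on $(u_c,u_{c'})$, and on it these two variables translate $F(x)$ and $F(x')$ separately. The area formula in dimension $2d$ shows, as in Lemma \ref{lem:KR}, that the expected contribution equals
\[
\sum_{c\ne c'}\EE\iint_{P_{c,c'}}\mathfrak p_{\rho_2}\big(v-F_0(x)\big)\,\mathfrak p_{\rho_2}\big(v'-F_0(x')\big)\,dx\,dx',
\]
where $F_0=F|_{u_c=u_{c'}=0}$. This function of $(v,v')$ has Lipschitz constant at most $C\rho_2^{-\kappa(2d+1)}$. Its oscillation is therefore at most $C\tau\rho_2^{-\kappa(2d+1)}\le C\rho^{2d+4}$.

\medskip
\emph{Very close pairs: $\delta\le e^{-Kn}$.} We have $\|DF\|\le2\Lambda^n$ and $\|D^2F\|\le C\Lambda^{3n}$. So we can fix $K$ such that $F$ is injective on the ball of radius $2\Lambda e^{-Kn}$ around any point where $|\det DF|\ge1$. Given $x$, all its very close partners $x'$ lie within $\Lambda e^{-Kn}$ of $x+v-v'$. Hence there is at most one, and its weight is at most $e^{-an/2}$. By \eqref{eq:avoid} and \eqref{eq:KR2}, the expected contribution is at most
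\[
e^{-an/2}\,\EE W_Q(v)\le e^{-an/2}\rho_1^{-\kappa d}\le\rho^{2d+4}
\]
for small $\eps$.

\medskip
\emph{Close pairs: $e^{-Kn}<\delta\le4\rho_2$.} We cover this range by $O(n)$ intervals $(t/2,t]$ with $t\le4\rho_2$. By \eqref{eq:avoid}, Lemma \ref{lem:pair} applies with the cells of scale $\rho_1$. After summing over these cells, the expected contribution of one interval is at most
\begin{equation}\label{eq:close}
C\rho^{-2\kappa d}\ \EE\int t^{-d}\Leb\{x'\in B_x:\ |x'_{n-1}-x_{n-1}|\le t\}\,dx,
\end{equation}
where $B_x=\overline B(x+v-v',\Lambda t)$.

Let $\ell=\lfloor\log(\delta_0/(2\Lambda\rho_2))/\log\Lambda\rfloor$. For small $\eps$ we have $\ell<n$. Since $f^\ell$ is injective on $B_x$, we get $L^\ell1_{B_x}\le Ce^{-a\ell}\le C\rho_2^\alpha$, and so $L^{n-1}1_{B_x}\le C\rho_2^\alpha L^{n-1-\ell}1$. The integral in \eqref{eq:close} is thus at most
\[
C\rho_2^\alpha\int\Big(t^{-d}\int_{B(y,t)}L^{n-1-\ell}1\Big)\,L^{n-1}1(y)\,dy\le C\rho_2^\alpha\,\|L^{n-1-\ell}1\|_{L^2}\|L^{n-1}1\|_{L^2}\le C\rho_2^\alpha .
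\]
The close pairs therefore contribute at most $Cn\rho^{\alpha A-2\kappa d}\le C\rho^{2d+4}$.
\end{proof}

\subsection{Comparison with the smoothed trace}

Consider the measures
\[
T_n=\sum_{p\in\First_n^\eps}w_n(p)\,\delta_p,\qquad\widetilde T_n=1_{\mathcal F}\,\psi_\tau(F)\,dx .
\]
By \eqref{eq:avoid}, every $x\in\mathcal F$ with $|F(x)|\le\tau$ ends in a cell of scale $\rho_1$. In particular, the points of $\First_n^\eps$ are almost surely non-degenerate.

Let $D=\{|\det DF|<e^{an/2}\}$. Lemma \ref{lem:det} and \eqref{eq:KR} give
\[
\EE\,T_n(D)+\EE\,\widetilde T_n(D)\le C\big(\rho^{-\kappa d}+\tau^{-d}\big)\rho^{-\kappa}e^{-an/(2d)}\le\rho^2
\]
for small $\eps$. On the other hand $T_n(Q\setminus D)=W_Q(0)$, while $\widetilde T_n(Q\setminus D)=\int W_Q(v)\psi_\tau(v)\,dv$ by the area formula. By Proposition \ref{prop:var}, the difference has expected modulus at most $C\rho^{d+2}$. Hence
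\[
\EE\sum_Q|T_n(Q)-\widetilde T_n(Q)|\le C\rho^2 .
\]
By Markov's inequality and the Borel--Cantelli lemma, almost surely $\sum_Q|T_n(Q)-\widetilde T_n(Q)|\le\rho$ for all large $n$. This holds simultaneously for all small rational $\eps$.

Fix such an $f$, and let $\theta$ be as in \eqref{eq:gap}. If $\eps$ is small in terms of $\theta$, the right hand sides of \eqref{eq:sm1} and \eqref{eq:sm2} decay exponentially. Thus $\widetilde T_n$ has bounded mass and is exponentially close to $\nu_n$ on Lipschitz functions. Replacing $\varphi$ by a constant on each cube, we also get $|\int\varphi\,dT_n-\int\varphi\,d\widetilde T_n|\le C\rho\|\varphi\|_{\Lip}$. This is the periodic orbit formula for $\First_n^\eps$.\qed

\section{Proof of Theorem \ref{thm:rec}}\label{sect:D}

Since $\Rec_n^\eps$ decreases with $\eps$, it is enough to treat a fixed rational $\eps\le\log2$. Let $f_*\in\PH^r$ be virtually expanding. Let $\cW$ be a neighborhood as in Proposition \ref{prop:LY}, on which the same cone field works. For $f\in\cW$, let $e_f$ be the positive unit vector field of $E^c$, and write $Df\,e_f=\lambda_f\cdot(e_f\circ f)$ with $\lambda_f>0$. Both $e_f(x)$ and $\lambda_f(x)$ are continuous in $(f,x)$.

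\subsection{Reduction to one parameter}

Let $\eps_1>0$ be a small constant, determined by Lemma \ref{lem:lin} below. For a scale $\rho$ put
\[
Y(x)=\sum_{c\in G_\rho}\beta\Big(\frac{x-c}\rho\Big)\,e_{f_*}(f_*(c)).
\]
If $\cW$ and $\rho$ are small enough, then for all $f\in\cW$
\begin{equation}\label{eq:Y}
Y(x)=m(x)\,e_f(f(x))+O(\eps_1),\qquad1\le m(x)\le C .
\end{equation}
In a model, adding $tY$ to $f$ amounts to translating the finitely many variables $u_c$ of scale $\rho$, and their law is absolutely continuous. By Theorem \ref{thm:ve}, Lemma \ref{lem:local} and Fubini's theorem, it suffices to prove the following statement.

\medskip
\noindent\emph{Let $I$ be a compact interval such that $f_t=f+tY\in\cW$ for all $t$ in an open interval $I'\supset I$. Then the conclusions of Theorem \ref{thm:rec} hold for $f_t$, for almost every $t\in I$.}
\medskip

We write $x_j=f_t^j(x)$, $\lambda=\lambda_{f_t}$ and $F(x,t)=x_n-x$. Cover $\TT^d$ by finitely many small closed boxes $U$, each contained in an open box $U'$ on which a fixed hyperplane $H$ lies inside the cones. On $U'$ we use coordinates $x=(z,y)\in H\oplus H^\perp$, and we consider the maps
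\[
G_y(z,t)=F((z,y),t)
\]
between spaces of dimension $d$. Finally, let
\[
S_j=\sum_{i=1}^j\lambda(x_i)\lambda(x_{i+1})\cdots\lambda(x_{j-1}),
\]
where an empty product equals $1$. Thus $S_j\ge1$ for $j\ge1$.

\begin{lema}\label{lem:lin}
If $\eps_1$ is small and $n$ is large, then $DG_y$ is invertible at every $(x,t)\in U'\times I'$, and
\[
|\det DG_y|\asymp\frac{J^n(x)\,S_n}{\lambda(x_0)\cdots\lambda(x_{n-1})}
\]
with uniform constants. If $DG_y(\dot z,\dot t)=\omega$, the induced variations satisfy $|\dot t|\le C|\omega|$ and $|\dot x_j|\le C(1+S_j/S_n)|\omega|$ for $0\le j\le n$.
\end{lema}

\begin{proof}
We have $\dot x_0=\dot z\in H$ and $\dot x_{j+1}=Df_t\,\dot x_j+Y(x_j)\dot t$. The hyperplanes $H_j=Df_t^jH$ lie in the cones, so they are uniformly transverse to $E^c$. Write $\dot x_j=v_j+s_je_{f_t}(x_j)$ with $v_j\in H_j$. Then $s_0=0$, and by \eqref{eq:Y}
\[
s_{j+1}=\lambda(x_j)s_j+m_j\dot t,\qquad v_{j+1}=Df_t\,v_j+O(\eps_1)\dot t,\qquad\tfrac12\le m_j\le C .
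\]
Since all the terms have the same sign, $|s_j|\asymp S_j|\dot t|$. In particular $|\dot t|\le C|\dot x_n|/S_n$. The hyperplanes $H_j$ are uniformly contracted backwards, at some rate $\vartheta<1$. Hence
\[
|v_j|\le C\vartheta^{n-j}|v_n|+C\eps_1|\dot t|\le C(\vartheta^{n-j}+\eps_1)|\dot x_n| .
\]

The map $(\dot z,\dot t)\mapsto(v_n,s_n)$ is triangular and invertible. Its determinant is comparable to $S_n$ times the Jacobian of $Df_t^n|_H$, and this Jacobian is comparable to $J^n(x)/\prod_{j<n}\lambda(x_j)$. Finally $\omega=\dot x_n-v_0$, and $|v_0|\le|\dot x_n|/2$ if $\eps_1$ is small and $n$ is large. So $\dot x_n\mapsto\omega$ is a linear map within $1/2$ of the identity. All the assertions follow.
\end{proof}

By the lemma, $\Gamma=\{(x,t)\in U'\times I':F(x,t)=0\}$ is a $C^1$ curve, locally parametrized by $y$. By Cramer's rule,
\begin{equation}\label{eq:cramer}
\Big|\frac{dt}{dy}\Big|=\frac{|\det D_xF|}{|\det DG_y|}\qquad\text{along }\Gamma .
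\end{equation}
Sard's theorem for the function $t$ on $\Gamma$ shows that, for almost every $t$, all the fixed points of $f_t^n$ are non-degenerate. This holds for all large $n$. It then holds for all $n$, because a degenerate fixed point of $f_t^n$ is degenerate for every multiple of $n$.

\subsection{Tubes around recurrent orbits}

Call $x\in\Fix(f_t^n)$ \emph{marked} if $S_j\le S_n$ for all $j\le n$. Every periodic orbit contains a marked point. Indeed, the quantity
\[
S_j^*=\sum_{i=j-n+1}^j\lambda(x_i)\cdots\lambda(x_{j-1})
\]
is defined for $j\in\zz/n\zz$ and satisfies $S_j\le S_j^*$ and $S_n=S_n^*$. It suffices to start the orbit where $S_j^*$ is maximal.

Let $\mathcal M$ be the set of $(x,t)\in U\times I$ such that $x$ is marked and belongs to $\Rec_n^\eps$ for $f_t$. By \eqref{eq:cramer} and the area formula on $\Gamma$,
\begin{equation}\label{eq:slice}
\int_I\sum_{x:\,(x,t)\in\mathcal M}w_n(x)\,dt\le\int\sum_{(z,t):\,((z,y),t)\in\mathcal M}\frac1{|\det DG_y(z,t)|}\,dy .
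\end{equation}

Let $\eps_2=\alpha\eps/(48(d+1))$. Choose $\delta_1\le\delta_0/2$ so that the closed $\delta_1$-neighborhoods of $U$ and $I$ lie in $U'$ and $I'$, and so that $\log\lambda$ and $\log J^1$ change by at most $\eps_2$ when $x$ and $t$ move by at most $\delta_1$.

Fix $(x,t)\in\mathcal M$, with $x=(z,y)$. Say that $(x',t')$ is \emph{near} $(x,t)$ if $|t'-t|\le\delta_1$ and $|x'_j-x_j|\le\delta_1$ for $0\le j\le n$. At such a point $S_j/S_n\le e^{2\eps_2n}$, because $x$ is marked. Also, by Lemma \ref{lem:lin}, $|\det DG_y|$ is there at most $Ce^{3\eps_2n}$ times its value at $(z,t)$.

Let $|\omega|<e^{-3\eps_2n}$, and lift the segment $[0,\omega]$ through the local diffeomorphism $G_y$, starting at $(z,t)$. As long as the lift is near $(x,t)$, Lemma \ref{lem:lin} shows that $t$ and all the $x_j$ have moved by at most $Ce^{-\eps_2n}$. This is less than $\delta_1$ for large $n$, so the lift exists on the whole segment. We obtain an inverse branch of $G_y$ on the ball $B(0,e^{-3\eps_2n})$. Its image consists of points near $(x,t)$ and has volume at least
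\[
C^{-1}e^{-3(d+1)\eps_2n}\,|\det DG_y(z,t)|^{-1}.
\]

For a fixed $y$, the images associated with different points of $\mathcal M$ are disjoint, by uniqueness of path lifting. By Lemma \ref{lem:rec}(2), every $(z',t')$ in one of them satisfies $(z',y)\in\mathcal R_n^\eps(f_{t'})$. By Lemma \ref{lem:rec}(1), the right hand side of \eqref{eq:slice} is therefore at most
\[
Ce^{3(d+1)\eps_2n}\int_{I'}\Leb\big(\mathcal R_n^\eps(f_{t'})\big)\,dt'\le Cn^2e^{-\alpha\eps n/16}.
\]
The set $\Rec_n^\eps$ is invariant and the weight is constant along orbits. So the total weight of $\Rec_n^\eps$ is at most $n$ times that of its marked points. Summing over the boxes, its integral over $I$ is at most $Cn^3e^{-\alpha\eps n/16}$. Markov's inequality and the Borel--Cantelli lemma finish the proof.\qed

\section{Proof of Theorem \ref{thm:main}}\label{sect:A}

The statement on physical measures follows from Theorem \ref{thm:ve} and the discussion after Proposition \ref{prop:LY}.

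For item (1), we again consider a model supported in a neighborhood $\cW$ given by Proposition \ref{prop:LY}. Let $\eps$ be a small rational number and $\eps'=A''\eps$, where $A''\ge1$ is an integer with $\alpha A''/8\ge\kappa d+1$. We have
\[
\First_n^\eps\subset\Iso_n^\eps\subset\First_n^{\eps'}\cup\big(\Iso_n^\eps\cap\Rec_n^{\eps'}\big).
\]
Each orbit in $\Iso_n^\eps$ contains a point $x$ such that $x_{n-1}$ is at distance more than $e^{-\eps n}$ from $x_0,\dots,x_{n-2}$. By Lemma \ref{lem:KR}, these orbits are almost surely non-degenerate. If the orbit also lies in $\Rec_n^{\eps'}$, then $x\in\mathcal R_n^{\eps'}(f)$ by Lemma \ref{lem:rec}(2). We apply \eqref{eq:KR2} with the largest scale not exceeding $e^{-\eps n}/4$, and then Lemma \ref{lem:rec}(1). The expected weight of $\Iso_n^\eps\cap\Rec_n^{\eps'}$ is at most
\[
Cn\,e^{\kappa d\eps n}\,n^2e^{-\alpha\eps'n/8}\le Cn^3e^{-\eps n}.
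\]
So this weight almost surely decays exponentially.

By Theorem \ref{thm:first}, the total weights of $\First_n^\eps$ and $\First_n^{\eps'}$ are both exponentially close to $\nu_n(\TT^d)$. Hence $\Iso_n^\eps\setminus\First_n^\eps$ has exponentially small weight, and $\Iso_n^\eps$ satisfies the periodic orbit formula. Since $\Iso_n^\eps$ increases with $\eps$, the same follows for small irrational $\eps$.

Item (2) follows from Theorems \ref{thm:first} and \ref{thm:rec}, because $\Fix(f^n)=\First_n^\eps\cup\Rec_n^\eps$.

For item (3), take $\varphi=1$ in item (2). This gives
\[
\sum_{p\in\Fix(f^n)}w_n(p)=\sum_{i:\ q_i\mid n}q_i+\varrho_n,\qquad\varrho_n=O(\theta^n).
\]
Therefore $d_f(z)=\prod_i(1-z^{q_i})\cdot\exp(-\sum_n\varrho_nz^n/n)$, and the last series converges for $|z|<1/\theta$.\qed

\section{Proof of Corollary \ref{cor:goy}}\label{sect:cor}

Let $f\in\PH^r$ satisfy Theorem \ref{thm:main}, and let $T_n=\sum_{p\in\Fix(f^n)}w_n(p)\delta_p$. This measure is invariant, has bounded mass, and $T_n-\nu_n\to0$ weakly. Let $\lambda_n(x)=\|Df^n_x|_{E^c}\|$.

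For $p\in\Fix(f^n)$, one eigenvalue of $Df^n_p$ is $\lambda_n(p)$. The other $d-1$ belong to an invariant hyperplane inside the cone, so their moduli tend to infinity uniformly with $n$. Hence, uniformly in $p$,
\begin{equation}\label{eq:ratio}
\frac{1}{J_n^u(p)}=(1+o(1))\,\frac{|1-\lambda_n(p)|}{\max(1,\lambda_n(p))}\,w_n(p).
\end{equation}
The middle factor is at most $1$, and it tends to $1$ as $|\log\lambda_n(p)|\to\infty$.

Suppose that all the center exponents are smaller than $-2\chi<0$. The positive case is symmetric. The continuous functions $\phi_k=\max(\frac1k\log\lambda_k+2\chi,0)$ satisfy $\int\phi_k\,d\mu_i\to0$ as $k\to\infty$, by the ergodic theorem. For $p\in\Fix(f^n)$, the average of $\frac1k\log\lambda_k$ over the orbit of $p$ equals $\frac1n\log\lambda_n(p)$. By convexity, $\phi_n(p)$ is at most the average of $\phi_k$ over that orbit. Using the invariance of $T_n$, we get
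\[
\limsup_{n\to\infty}\ \chi\,T_n\{\lambda_n\ge e^{-\chi n}\}\le\limsup_{n\to\infty}\int\phi_k\,dT_n\le\sum_iq_i\int\phi_k\,d\mu_i
\]
for every $k$. So $T_n\{\lambda_n\ge e^{-\chi n}\}\to0$. By \eqref{eq:ratio}, the measures $\sum_p\delta_p/J^u_n(p)$ and $T_n$ differ by $o(1)$ in total variation, which proves the corollary.\qed

\end{document}
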